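\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Lp}[1]{\mathrm{L}^{#1}}
\newcommand{\Sob}{\mathrm{H}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\checkH}{\check{\mathrm{H}}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\PC}{P_{\mathcal{C}}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
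\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Realisations of elliptic operators on rough domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper studies elliptic systems of any order, with Lipschitz principal coefficients, on open sets with rough boundary. Bandara, Goffeng and Saratchandran described the Cauchy data space on a smooth compact manifold with boundary by means of a Calder\'on projection. We determine exactly the open sets on which this description holds in $\Lp{p}$, $1<p<\infty$; they include all domains with continuous boundary. We then show that if the boundary has finite upper Minkowski content, every regular self-adjoint realisation, semi-bounded or not, obeys the Weyl law with the optimal remainder $O(\lambda^{(n-1)/m})$. The same holds for the Dirichlet and Neumann Laplacians on Lipschitz domains, which removes the logarithm from Courant's remainder estimate in all dimensions.
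\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\parindent0cm
\setlength{\parskip}{.55\baselineskip}

\section{Introduction}

The realisations of an elliptic operator are parametrised by subspaces of its Cauchy data space, the space of boundary values of the maximal domain. B\"ar-Ballmann \cite{BB} and B\"ar-Bandara \cite{BBan} built a theory of first order boundary value problems on a concrete description of this space. Bandara-Goffeng-Saratchandran \cite{BGS} did the same in general order, starting from the Calder\'on projection of Seeley \cite{seeley66}, who also treated $\Lp{p}$. As an application they obtained the leading term of the Weyl law for semi-bounded regular realisations. In these works the boundary and the coefficients are smooth.

Rough versions of the theory exist for particular operators. Ballmann-Br\"uning-Carron \cite{BBC} treated Dirac-Schr\"odinger systems with Lipschitz coefficients. For Laplace type operators, Gesztesy-Mitrea \cite{GM} and Behrndt-Micheler \cite{BM} described the traces of the maximal domain on quasi-convex and on Lipschitz domains, and we follow them in defining such traces by duality. Calder\'on projections for $\Sob^1$-solutions of the Helmholtz equation are available on extension domains \cite{claret}.

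The remainder in the Weyl law is more sensitive to roughness. For an operator of order $m$ in dimension $n$ with smooth data, the optimal bound $O(\lambda^{(n-1)/m})$ goes back to H\"ormander \cite{hor68} on closed manifolds, and to Seeley \cite{seeley80} and Ivrii \cite{ivrii84}, among others, for classical boundary conditions. Work of Zielinski, Ivrii and Bronstein reduced the smoothness required of the coefficients and the boundary to $\mathrm{C}^1$ with a logarithmic or Dini modulus of continuity for the derivative; see \cite{BI,ivrii03} and the accounts in \cite{mikkelsen,FL}. On general Lipschitz domains the best bound known to us, even for the Dirichlet Laplacian, is $O(\lambda^{(n-1)/2}\log\lambda)$, which comes from Courant's method of 1920 \cite{courant,lapidus,NS}. Frank-Larson \cite{FL} removed the logarithm, and found the second term, for Riesz means of every positive order, but not for the counting function. For the Dirichlet Laplacian on a rectifiable Jordan domain in the plane, Baur \cite{baur} has recently expressed the remainder exactly through the eigenphases of a unitary monodromy introduced by Tang-Wang \cite{TW}.

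The purpose of this paper is to find the natural generality of both results of \cite{BGS}. For the Cauchy data space we obtain a necessary and sufficient condition on the domain. For the Weyl law we obtain the optimal remainder with rough boundary, rough coefficients and arbitrary regular boundary conditions at the same time. {\bf The proof of the Weyl law uses neither wave propagation nor a Tauberian theorem.} It compares signatures of quadratic forms, cutting and pasting their symbols until only exactly solvable forms remain.

\subsection{Main results}

Let $X$ be a smooth complete Riemannian manifold of dimension $n\geq2$ without boundary, and let $\Omega\subseteq X$ be open and relatively compact. Sections of the bundles $E,F\to X$ are paired using a positive density and hermitian metrics, which need only be locally Lipschitz. Throughout, $D$ is an elliptic differential operator of order $m\geq1$ from $E$ to $F$, defined near $\Ob$, and we assume that
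\begin{quote}
\emph{$D$ and its formal adjoint $D^\dagger$ are differential operators with locally bounded measurable coefficients and locally Lipschitz principal coefficients.}
\end{quote}
Examples are smooth operators, first order operators with Lipschitz symbol and bounded potential, and Laplace-Beltrami operators of Lipschitz metrics.

Fix $1<p<\infty$, with dual exponent $p'$. The operator $D_{\min}$ is the closure in $\Lp{p}(\Omega)$ of $D$ on $\mathrm{C}^\infty_{\rm c}(\Omega;E)$, and $D^\dagger_{\min}$ is defined likewise in $\Lp{p'}(\Omega)$. Their adjoints are $D^\dagger_{\max}$ and $D_{\max}$. A \emph{realisation} is an operator between $D_{\min}$ and $D_{\max}$. We use three Sobolev spaces on $\Omega$,
$$\Sob^{m,p}_0(\Omega)\subseteq\mathring{\Sob}^{m,p}(\Omega)\subseteq\Sob^{m,p}(\Ob).$$
The first is the closure of $\mathrm{C}^\infty_{\rm c}(\Omega)$, the second consists of the sections whose extension by zero is in $\Sob^{m,p}(X)$, and the third of all restrictions from $\Sob^{m,p}(X)$. We call $\Omega$ \emph{$(m,p)$-stable} if the first two agree. Conditions of this kind are classical in potential theory \cite[Chapter 11]{AH}. Every domain whose boundary is locally the graph of a continuous function is stable, by translation and mollification. A slit disc is not.

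The boundary pairing is
$$\omega(u,v):=\ip{Du,v}_\Omega-\ip{u,D^\dagger v}_\Omega,\qquad u\in\dom(D_{\max}),\quad v\in\dom(D_{\max}^\dagger).$$
Set $\HH^+:=\Sob^{m,p}(\Ob;E)/\Sob^{m,p}_0(\Omega;E)$, let $\HH^-$ be the antidual of $\Sob^{m,p'}(\Ob;F)/\Sob^{m,p'}_0(\Omega;F)$, and define the trace map
$$\gamma:\dom(D_{\max})\to\HH^-,\qquad\gamma u:=\omega(u,\cdot).$$
As in \cite{BGS}, a closed realisation is \emph{semi-regular} if its domain lies in $\Sob^{m,p}(\Ob;E)$, and \emph{regular} if its adjoint is semi-regular too.

\begin{mainthm}
\label{main:cauchy}
The following are equivalent:
\begin{enumerate}[a)]
\item $\Omega$ is $(m,p)$-stable and $(m,p')$-stable.
\item $\ker\gamma=\dom(D_{\min})$, and $\Sob^{m,p}(\Ob;E)$ is dense in $\dom(D_{\max})$.
\end{enumerate}
If they hold, then $\gamma$ identifies $\HH^+$ with a dense subspace of $\HH^-$, and:
\begin{enumerate}[(i)]
\item There is a bounded projection $\PC$ of $\HH^-$ onto the Hardy space $\gamma\ker(D_{\max})$ that restricts to a bounded projection of $\HH^+$. The range of $\gamma$ is
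$$\checkH(D)=\PC\HH^-\oplus(1-\PC)\HH^+,$$
and $\gamma$ induces a Banach space isomorphism of $\dom(D_{\max})/\dom(D_{\min})$ onto this direct sum.
\item Setting $\dom(D_{\rm B}):=\gamma^{-1}B$ gives a bijection from (closed) subspaces $B\subseteq\checkH(D)$ to (closed) realisations. One has $(D_{\rm B})^*=D^\dagger_{{\rm B}^*}$, where $B^*$ is the annihilator of $B$ under $\omega$.
\item A closed realisation $D_{\rm B}$ is semi-regular if and only if $B\subseteq\HH^+$. The space $B=(1-\PC)\HH^+$ defines a regular realisation, and every regular realisation is Fredholm.
\end{enumerate}
\end{mainthm}

This is proved in Subsection \ref{subsec:calderon} (see page \pageref{subsec:calderon}). Suppose that $p=2$ and that the coefficients and $\Sigma=\partial\Omega$ are smooth. Then the trace theorem and Green's formula \cite[Section 2.3]{BGS} identify $\HH^+$ with $\bigoplus_{j<m}\Sob^{m-\frac12-j}(\Sigma;E)$, the space $\HH^-$ with $\bigoplus_{j<m}\Sob^{-\frac12-j}(\Sigma;E)$, and $\gamma$ with the full trace, so we recover the description in \cite[Theorem 1]{BGS}. Condition b) says that the trace is determined by continuity from smooth sections and has the right kernel. This is the starting point of that description, which therefore extends to no larger class of open sets. In our generality $\PC$ is only a bounded operator, with no pseudodifferential structure claimed.

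For the spectral results let $p=2$ and $D=D^\dagger$, and let $D_e$ be a self-adjoint realisation. Stability of $\Omega$ is not needed. We assume one of the following two conditions, each of which comes with a function $v$ measuring the boundary.
\begin{enumerate}[({R}1)]
\item $D_e$ is regular. Here $v(t):=t+|\{x\in X:\dist(x,\partial\Omega)<t\}|$.
\item $\dom(|D_e|^{s/m})\subseteq\Sob^{s,2}(\Ob;E)$ for some $0<s<1$. Here $v(t):=t+|\{x\in\Omega:\dist(x,\partial\Omega)<t\}|$.
\end{enumerate}
By interpolation, (R2) holds on any $\Omega$ if the form domain lies in $\Sob^{m/2,2}_0(\Omega)$, as for the Dirichlet problem. On a Lipschitz domain it holds if the form domain lies in $\Sob^{m/2,2}(\Ob)$, as for Neumann, Robin and mixed problems. Either condition makes the spectrum discrete. Let $N(\lambda)$ be the number of eigenvalues of $D_e$ in $(0,\lambda)$; the negative eigenvalues are counted by passing to $-D$.

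\begin{mainthm}
\label{main:weyl}
Under {\rm(R1)} or {\rm(R2)}, as $\lambda\to\infty$,
$$N(\lambda)=c^+\lambda^{\frac nm}+O\Big(\int_{\lambda^{-1/m}}^1\frac{v(t)}{t^{n+1}}\,\mathrm{d}t\Big),\qquad c^+:=\frac{1}{(2\pi)^n}\int_{T^*\Omega}\Tr 1_{(0,1)}(\sigma_D(x,\xi))\,\mathrm{d}x\,\mathrm{d}\xi.$$
In particular, if $v(t)=O(t)$ as $t\to0$, for instance if $\Omega$ is a Lipschitz domain, then
$$N(\lambda)=c^+\lambda^{\frac nm}+O(\lambda^{\frac{n-1}{m}}).$$
\end{mainthm}

The proof is completed in Subsection \ref{subsec:weylproof} (see page \pageref{subsec:weylproof}). The last remainder cannot be improved, nor can a second term be split off in general, because on a hemisphere the eigenvalue multiplicities of the Laplacian are of this order. Some regularity of $D_e$ is needed, since a general self-adjoint realisation need not have discrete spectrum. For comparison, \cite[Theorem 8]{BGS} gives the remainder $o(\lambda^{n/m})$ for smooth data, positive symbol and semi-bounded $D_e$. To our knowledge Theorem \ref{main:weyl} is new already for a Lipschitz metric on a closed manifold.

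For the Dirichlet Laplacian the estimate becomes an inequality with no hypothesis on the boundary.

\begin{mainthm}
\label{main:dirichlet}
There is a constant $C_n$, depending only on $n$, such that for every bounded open set $\Omega\subseteq\R^n$ and every $\lambda>0$ the Dirichlet Laplacian satisfies
$$\Big|N(\lambda)-\frac{|\Omega|\,\lambda^{n/2}}{(4\pi)^{n/2}\Gamma(1+\frac n2)}\Big|\leq C_n\lambda^{n/2}\,\big|\{x\in\Omega:\dist(x,\partial\Omega)<\lambda^{-1/2}\}\big|.$$
\end{mainthm}

This is proved in Subsection \ref{subsec:dirichlet} (see page \pageref{subsec:dirichlet}). The universal bound of Netrusov-Safarov \cite{NS} involves an integral over all boundary layers of width at least $\lambda^{-1/2}$, and this integral produces the logarithm. We do not compute $C_n$.

\subsection{Overview of contents}

Section \ref{sec:cauchy} constructs the Calder\'on projection and proves Theorem \ref{main:cauchy}. Section \ref{sec:lattice} contains the main new argument, a comparison theorem for the number of negative eigenvalues of hermitian matrices on a lattice. Section \ref{sec:weyl} reduces Theorems \ref{main:weyl} and \ref{main:dirichlet} to that theorem. Appendix \ref{app:prep} supplies a normal form for hermitian matrix functions.

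\subsection{Notation}

Pairings are linear in the first variable. We write $a\lesssim b$ for $a\leq Cb$, and $1_Y$ for the indicator function of $Y$. The numbers of positive and negative eigenvalues of a self-adjoint operator $A$ are $n_\pm(A)$. We often use that $n_-(G^*AG)\leq n_-(A)$, and that $n_-(A)\geq n_-(A')-r$ if $A\leq A'$ as forms on a subspace of codimension $r$. In a trivialising chart the pairing of sections of $E$ is $\int\ip{\rho_Eu,v}\,\mathrm{d}x$, with $\rho_E$ a positive definite Lipschitz matrix function.

\section{The Cauchy data space of a rough domain}
\label{sec:cauchy}

\subsection{Setup}

Let $\Sob^{-j,p}$ denote the antidual of $\Sob^{j,p'}$. Our assumption on $D$ shows that locally $D$ maps $\Sob^{m,p}\to\Lp{p}$ and, by duality, $\Lp{p}\to\Sob^{-m,p}$. By interpolation it maps $\Sob^{j,p}\to\Sob^{j-m,p}$ for $0\leq j\leq m$. In the same way, for $\phi$ smooth, $[D,\phi]$ maps $\Sob^{j,p}\to\Sob^{j+1-m,p}$ for $0\leq j<m$. In a chart, viewing $Du$ as a functional amounts to replacing $D$ and $D^\dagger$ by $\rho_FD$ and $\rho_ED^\dagger$, which are adjoint for the Euclidean pairing.

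\begin{lemma}
\label{lem:local}
Near any point, $D$ agrees with a differential operator $\tilde D$ on a torus which is an isomorphism $\Sob^{j,p}\to\Sob^{j-m,p}$ for $0\leq j\leq m$. If $u$ and $Du$ are locally in $\Lp{p}$ on an open set, then $u$ is locally in $\Sob^{m,p}$ there.
\end{lemma}

\begin{proof}
Let $D_0$ be the principal part frozen at the point. It acts on antiperiodic functions, whose frequencies avoid $0$, and it is an isomorphism between the stated spaces by the Marcinkiewicz multiplier theorem. Dilate a small ball to unit size, normalise $D$ accordingly, and put $\tilde D:=D_0+\chi(D-D_0)\chi$ for a fixed cutoff $\chi$. The second term and its formal adjoint have uniformly small coefficients. It therefore has small norm for $j=m$ and $j=0$, hence for all $j$, and a Neumann series inverts $\tilde D$.

If $u$ is locally in $\Sob^{j,p}$ with $0\leq j<m$ and $\phi$ has small support, then $\tilde D\phi u=\phi Du+[D,\phi]u\in\Sob^{j+1-m,p}$. So $\phi u\in\Sob^{j+1,p}$, and the second claim follows by induction.
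\end{proof}

By the closed graph theorem, the graph norm of $D$ is equivalent to the $\Sob^{m,p}$-norm on sections of $\Sob^{m,p}(X;E)$ supported in $\Ob$. Hence $\dom(D_{\min})=\Sob^{m,p}_0(\Omega;E)$, and $\ker(D_{\min})$ is finite-dimensional by Rellich's theorem.

\begin{lemma}
\label{lem:kernel}
For any $\Omega$ we have $\ker\gamma=\mathring{\Sob}^{m,p}(\Omega;E)$. The adjoint of $D$ with domain $\Sob^{m,p}(\Ob;E)$ is $D^\dagger$ with domain $\mathring{\Sob}^{m,p'}(\Omega;F)$.
\end{lemma}

\begin{proof}
Let $e_0$ denote extension by zero. Then $\gamma u=0$ means that $De_0u=e_0Du$. By Lemma \ref{lem:local} this implies $e_0u\in\Sob^{m,p}$. Conversely, if $e_0u\in\Sob^{m,p}$ then its derivatives of order at most $m$ vanish almost everywhere off $\Omega$, so $De_0u=e_0Du$. The second statement is the first one for $D^\dagger$.
\end{proof}

\subsection{A two-sided inverse}

Call a bounded operator on $\Lp{p}(\Omega)$ \emph{regularising} if its range lies in $\Sob^{m,p}(\Ob)$, and likewise for $p'$. It is then bounded into that space.

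\begin{proposition}
\label{prop:inverse}
Let $\Omega$ be $(m,p)$-stable and $(m,p')$-stable. Then $\ran(D_{\max})$ is closed and of finite codimension. Let $\pi_F$ be a bounded projection with kernel $\ran(D_{\max})$, and $\pi_E$ one with range $\ker(D_{\min})$. There is an operator $G:\Lp{p}(\Omega;F)\to\Lp{p}(\Omega;E)$ such that $G$ and $G^*$ are regularising and
$$DG=1-\pi_F,\qquad D^\dagger G^*=1-\pi_E^*.$$
\end{proposition}

\begin{proof}
Cover $\Ob$ by finitely many neighbourhoods as in Lemma \ref{lem:local}. Take subordinate cutoffs $\phi_j,\psi_j$ with $\psi_j=1$ near $\spt\phi_j$ and $\phi:=\sum\phi_j=1$ near $\Ob$. The operator $Q:=\sum\psi_j\tilde D_j^{-1}\phi_j$ satisfies $DQ=\phi-K$ and $D^\dagger Q^*=\phi-K_1$, where
$$K=-\sum[D,\psi_j]\tilde D_j^{-1}\phi_j\quad\text{and}\quad K_1=-\sum[D^\dagger,\phi_j](\tilde D_j^{-1})^*\psi_j$$
are compact on $\Lp{p}$ and $\Lp{p'}$. As $[D,\psi_j]$ vanishes near $\spt\phi_j$, Lemma \ref{lem:local} shows that $K$ maps $\Sob^{-m,p}\to\Lp{p}$. So $K^*$ maps $\Lp{p'}\to\Sob^{m,p'}$. If $u\in\Lp{p}$ is supported in $\Ob$, then $K_1^*u=u-QDu$ and $DK_1^*u=KDu\in\Lp{p}$, so $K_1^*u\in\Sob^{m,p}$. Now compress all these operators to $\Omega$. Then
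$$DQ=1-K,\qquad D^\dagger Q^*=1-K_1,$$
and $Q$, $Q^*$, $K^*$ and $K_1^*$ are regularising.

Since $1-K$ is Fredholm, $D\Sob^{m,p}(\Ob;E)$ is closed, has finite codimension, and admits a bounded right inverse of $D$ into $\Sob^{m,p}(\Ob;E)$. Its annihilator is $\ker(D^\dagger_{\min})$, by Lemma \ref{lem:kernel} and stability. This kernel also annihilates $\ran(D_{\max})$, so $D\Sob^{m,p}(\Ob;E)=\ran(D_{\max})$. Thus there is a regularising $R$ with $DR=1-\pi_F$. Symmetrically there is a regularising $R_1$ with $D^\dagger R_1=1-\pi_E^*$.

Put $G_1:=Q+R(K-\pi_F)$. The operator $K-\pi_F=(1-\pi_F)-DQ$ has range in $\ker\pi_F$, so $DG_1=1-\pi_F$. Since $\pi_F^*$ has range $\ker(D^\dagger_{\min})$, both $G_1$ and $G_1^*=Q^*+(K^*-\pi_F^*)R^*$ are regularising. Write $D^\dagger G_1^*=1-K_2$. Then
$$K_2^*=K_1^*-R\big(D^\dagger(K^*-\pi_F^*)\big)^*$$
is regularising. For $u\in\mathrm{C}^\infty_{\rm c}(\Omega;E)$ we have $K_2^*u=u-G_1Du\in\ker(D_{\max})$, so $DK_2^*=0$ by density. Finally put
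$$G:=G_1+(K_2^*-\pi_E)R_1^*.$$
Then $G$ and $G^*=G_1^*+R_1(K_2-\pi_E^*)$ are regularising, and $DG=DG_1$. Also $D^\dagger G^*=1-\pi_E^*$, because $K_2-\pi_E^*$ has range in $\ker\pi_E^*$.
\end{proof}

\subsection{The Calder\'on projection}
\label{subsec:calderon}

\begin{proof}[Proof of Theorem \ref{main:cauchy}]
The space $\Sob^{m,p}(\Ob;E)$ is a core for $D_{\max}$ exactly when the restriction of $D$ to it has adjoint $D^\dagger_{\min}$. So a) and b) are equivalent by Lemma \ref{lem:kernel}. Assume that they hold. The same lemma shows that $\gamma:\HH^+\to\HH^-$ is injective, and that its range has trivial annihilator and hence is dense.

Define $Pu:=u-GDu$ on $\dom(D_{\max})$ and $P^\dagger v:=v-G^*D^\dagger v$ on $\dom(D^\dagger_{\max})$. As $DPu=\pi_FDu=0$, the operator $P$ is a projection onto $\ker(D_{\max})$. It is bounded on $\Sob^{m,p}(\Ob;E)$. On $\dom(D_{\min})$ it equals $\pi_E$, by the adjoint of the identity $D^\dagger G^*=1-\pi_E^*$. So $P$ induces a bounded projection of $\HH^+$. The same holds for $P^\dagger$. Adding the identities
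$$\omega(Pu,v)=-\ip{u-GDu,D^\dagger v},\qquad\omega(u,P^\dagger v)=\ip{Du,v-G^*D^\dagger v}$$
gives
\begin{equation}
\label{eq:dualproj}
\omega(Pu,v)+\omega(u,P^\dagger v)=\omega(u,v).
\end{equation}
For $\ell\in\HH^-$ set $\PC\ell:=\ell\circ(1-P^\dagger)$. This is a bounded projection, and \eqref{eq:dualproj} reads $\PC\gamma=\gamma P$. In particular $\PC$ restricts to $P$ on $\HH^+$ and fixes $\gamma\ker(D_{\max})$.

Conversely, let $\ell\in\HH^-$. The functional $g\mapsto\ell(G^*g)$ is bounded on $\Lp{p'}$, so it equals $-\ip{u,g}$ for some $u\in\Lp{p}$. Then $(\PC\ell)(v)=-\ip{u,D^\dagger v}$. This vanishes on test sections $v$, so $u\in\ker(D_{\max})$ and $\PC\ell=\gamma u$. Thus $\PC\HH^-=\gamma\ker(D_{\max})$.

The decomposition $\gamma u=\PC\gamma u+\gamma GDu$ now shows that $\gamma$ is a bounded map into $\PC\HH^-\oplus(1-\PC)\HH^+$. Both summands lie in its range, and the open mapping theorem gives (i).

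Item (ii) follows from (i) and the definition of $\omega$. For (iii), note that $\gamma^{-1}\HH^+=\Sob^{m,p}(\Ob;E)$. By \eqref{eq:dualproj}, the annihilator of $(1-\PC)\HH^+=(1-\PC)\checkH(D)$ is the kernel of the projection induced by $P^\dagger$ on $\checkH(D^\dagger)$. This is semi-regular by (i) for $D^\dagger$. Finally, the domain of a semi-regular realisation embeds compactly in $\Lp{p}$, so the realisation has finite-dimensional kernel and closed range. Applying this also to the adjoint shows that regular realisations are Fredholm.
\end{proof}

\section{Counting negative eigenvalues on a lattice}
\label{sec:lattice}

\subsection{Preliminaries}

Let $\Theta$ be a compact subset of a Euclidean space, $\T:=\R/2\pi\Z$ and $q:=n+1$. A \emph{symbol} is a smooth square matrix function $a(\theta,\xi)=\sum_{z\in\Z^n}\hat a(\theta,z)\mathrm{e}^{iz\cdot\xi}$ defined near $\Theta\times\T^n$. Hermitian symbols $a$ and $g^*ag$, with $g$ an invertible symbol, are called \emph{congruent}.

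\begin{definition}
A \emph{configuration} consists of an integer $L\geq2$ and maps $\theta:(\Z/L\Z)^n\to\Theta$ and $W:(\Z/L\Z)^n\to[1/L,\infty)$ such that
\begin{align}
W(x)&\leq(1+|x-y|)^qW(y)&&\text{for all }x,y,\label{eq:temp}\\
|\theta(x)-\theta(y)|&\leq C_*W(x)&&\text{for }|x-y|=1.\label{eq:var}
\end{align}
\end{definition}

In this section, constants may depend on the symbols, on $C_*$ and on constants in the hypotheses, but not otherwise on the configuration. We put $\norm{W}_1:=\sum_xW(x)$ and write $A=O(W)$ if $\norm{W^{-1/2}AW^{-1/2}}\lesssim1$ on $\ell^2$. Such an $A$ has trace norm $\lesssim\norm{W}_1$. For hermitian $A$ the condition means $-CW\leq A\leq CW$. Define
$$\Op(a)u(x):=\sum_{z\in\Z^n}\hat a(\theta(x),z)u(x+z),\qquad\nu(a):=\sum_x\int_{\T^n}n_-(a(\theta(x),\xi))\frac{\mathrm{d}\xi}{(2\pi)^n},$$
the latter for hermitian $a$.

\begin{lemma}
\label{lem:calculus}
The operators $\Op(a)$ and $W^{\pm1/2}\Op(a)W^{\mp1/2}$ have norm $\lesssim1$, for any positive $W$ satisfying \eqref{eq:temp}. In a configuration,
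\begin{gather*}
\Op(a)\Op(b)=\Op(ab)+O(W),\qquad\Op(a)^*=\Op(a^*)+O(W),\\
\Tr\Op(a)=\sum_x\int_{\T^n}\Tr a(\theta(x),\xi)\frac{\mathrm{d}\xi}{(2\pi)^n}+O(\norm{W}_1).
\end{gather*}
\end{lemma}

\begin{proof}
The functions $\hat a(\cdot,z)$ and their Lipschitz constants on $\Theta$ decay rapidly in $z$. Conjugating the shift by $z$ with $W^{\pm1/2}$ costs at most a factor $(1+|z|)^{q/2}$. This gives the first claim. The errors in the product and the adjoint come from replacing $\theta(x+z)$ by $\theta(x)$ in a Fourier coefficient, and $|\theta(x+z)-\theta(x)|\lesssim(1+|z|)^{q+1}W(x)$ by \eqref{eq:temp} and \eqref{eq:var}. In the trace, the terms with $z\in L\Z^n\setminus\{0\}$ contribute $O(L^{n-1})$, and $L^{n-1}\leq\norm{W}_1$.
\end{proof}

\subsection{Solvable symbols}

\begin{definition}
\label{def:solvable}
Let $e,e'\in\Z^n$ satisfy $e\cdot e'=1$, and put $\varphi:=e'\cdot\xi-\varphi_0$ for a constant $\varphi_0$. An \emph{elementary} symbol is one of the form
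$$b=2\sin\varphi+|1+\mathrm{e}^{i\varphi}|^2\kappa=|1+\mathrm{e}^{i\varphi}|^2\big(\tan(\varphi/2)+\kappa\big),$$
where $\kappa$ is a hermitian symbol with $e\cdot\nabla_\xi\kappa=0$. A \emph{solvable} symbol is a finite direct sum of elementary symbols and constants $\pm1$.
\end{definition}

Integrating first in the direction $e$, we find for an elementary symbol that
\begin{equation}
\label{eq:volume}
\int_{\T^n}n_-(b)\,\mathrm{d}\xi=\int_{\T^n}\Tr\Big(\frac12-\frac1\pi\arctan\kappa\Big)\mathrm{d}\xi.
\end{equation}
The next lemma is an operator version of this formula. The identity \eqref{eq:maslov} in its proof is a form of the familiar expression for the Maslov index by eigenphases. For $U$ unitary and $K$ hermitian, put
$$M(U,K):=-i(U-U^*)+(1+U)^*K(1+U).$$

\begin{lemma}
\label{lem:count}
Let $U$ and $K$ act on $\C^d$. Suppose that some invertible $Z$ satisfies $Z^{-1}UZ=\mathrm{e}^{2\pi i/L}U$ and $ZK=KZ$. If $1+U$ and $M(U,K)$ are invertible, then
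$$\Big|n_-(M(U,K))-\Tr\Big(\frac12-\frac1\pi\arctan K\Big)\Big|\leq\frac dL.$$
\end{lemma}

\begin{proof}
Write $U=(1+iT)(1-iT)^{-1}$ with $T$ hermitian, and put $V:=(1+iK)(1-iK)^{-1}$. Then
$$M(U,K)=(1+U)^*(T+K)(1+U),\qquad UV-1=2i(1-iT)^{-1}(T+K)(1-iK)^{-1}.$$
We claim that, with $\arg$ taking values in $(0,2\pi)$,
\begin{equation}
\label{eq:maslov}
2\pi\,n_-(T+K)=\Tr\arg(UV)-2\Tr\arctan T-2\Tr\arctan K.
\end{equation}
Taking determinants shows that the right side lies in $2\pi\Z$. It is continuous along the path $(T+sK,(1-s)K)$, $0\leq s\leq1$, since $UV-1$ stays invertible. So we may assume $K=0$, and then \eqref{eq:maslov} is clear from the spectral theorem.

Conjugation by $Z$ shows that the spectra of $U$ and $UV$, with multiplicities, are invariant under rotation by $2\pi/L$. Each is thus a union of $d/L$ regular $L$-gons. On such a polygon, arguments chosen in $(0,2\pi)$ sum to within $\pi$ of $\pi L$, and arguments chosen in $(-\pi,\pi)$ sum to within $\pi$ of $0$. Hence $|\Tr\arg(UV)-\pi d|\leq\pi d/L$ and $|2\Tr\arctan T|\leq\pi d/L$.
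\end{proof}

\begin{proposition}
\label{prop:solvable}
If $b$ is solvable and $A=\Op(b)+O(W)$ is hermitian, then $|n_-(A)-\nu(b)|\lesssim\norm{W}_1$.
\end{proposition}

\begin{proof}
Since $A$ lies between the operators $\re\Op(b)\pm CW$, it suffices to treat one summand. For fixed $\epsilon>0$ there are only $O(\norm{W}_1)$ points where $W>\epsilon$. This settles the case $b=\pm1$.

Let $b$ be elementary. Put $S:=\Op(\mathrm{e}^{i\varphi})$ and $K:=\re\Op(\kappa)$, so that $A=M(S,K)+O(W)$. The operator $S$ is a unimodular multiple of the shift by $e'$, whereas $K$ involves only shifts orthogonal to $e$. Thus multiplication $Z$ by $\mathrm{e}^{2\pi i\,e\cdot x/L}$ satisfies the commutation relations of Lemma \ref{lem:count}. They persist for
$$U:=\mathrm{e}^{-i\varsigma w}S,\qquad K':=K+\varsigma C_2w,\qquad\text{where }w:=\min(\epsilon,C_1W),\quad\varsigma=\pm1.$$
We claim that $C_2$ and $\epsilon$ can be chosen, independently of $C_1$, so that
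\begin{equation}
\label{eq:push}
\varsigma\big(M(U,K')-M(S,K)\big)\geq w/2.
\end{equation}
Write $\norm{u}_w^2:=\ip{wu,u}$, $u_1:=Su$, $u_2:=u+u_1$ and $u_3:=(\mathrm{e}^{-i\varsigma w}-1)u_1$. Then
$$\ip{M(U,K')u,u}=2\im\ip{u_1+u_3,u}+\ip{K'(u_2+u_3),u_2+u_3}.$$
The weight $w$ satisfies \eqref{eq:temp}, so $K$ is bounded for $\norm{\cdot}_w$ uniformly in $C_1$ and $\epsilon$. Using $|u_3|\leq w|u_1|$ and $|u_3+i\varsigma wu_1|\leq w^2|u_1|/2$, we obtain
\begin{align*}
2\varsigma\im\ip{u_3,u}&\geq\norm{u}_w^2+\norm{u_1}_w^2-\norm{u_2}_w^2-\epsilon\norm{u}_w\norm{u_1}_w,\\
|\ip{K(u_2+u_3),u_2+u_3}-\ip{Ku_2,u_2}|&\leq C\norm{u_1}_w\norm{u_2}_w+C\epsilon\norm{u_1}_w^2,\\
C_2\norm{u_2+u_3}_w^2&\geq\tfrac12C_2\norm{u_2}_w^2-C_2\epsilon^2\norm{u_1}_w^2.
\end{align*}
Taking $C_2$ large and then $\epsilon$ small gives \eqref{eq:push}.

Now take $C_1$ large. Then $\varsigma(M(U,K')-A)$ is positive definite on the sequences that vanish where $C_1W>\epsilon$, a subspace of codimension $O(\norm{W}_1)$. This remains true after an arbitrarily small scalar rotation of $U$ and translation of $K'$, so we may assume that Lemma \ref{lem:count} applies. The two signs of $\varsigma$ give a lower and an upper bound for $n_-(A)$. As $K'-K$ has trace norm $O(\norm{W}_1)$ and $d/L\lesssim L^{n-1}$, we conclude that
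$$n_-(A)=\Tr\Big(\frac12-\frac1\pi\arctan K\Big)+O(\norm{W}_1).$$
Finally, $\arctan K=\int_0^1(1+s^2K^2)^{-1}K\,\mathrm{d}s$, and Lemma \ref{lem:calculus} gives $(1+s^2K^2)\Op((1+s^2\kappa^2)^{-1}\kappa)=K+O(W)$ uniformly in $s$. So $\arctan K-\Op(\arctan\kappa)$ has trace norm $O(\norm{W}_1)$. The trace formula of Lemma \ref{lem:calculus} and \eqref{eq:volume} finish the proof.
\end{proof}

\subsection{Cutting and pasting symbols}

Following Ivrii, we call a hermitian symbol $a$ \emph{microhyperbolic} if at each point of $\Theta\times\T^n$ there is an $e\in\R^n$ such that $e\cdot\nabla_\xi a$ is positive definite on $\ker a$. Equivalently, $e\cdot\nabla_\xi a+Ca^2>0$ at that point for some $C$, so the condition is open. The last step of the next proof is the rotation trick of $K$-theory, used in the spirit of the relative index theorem of Gromov-Lawson \cite{GL}.

\begin{proposition}
\label{prop:paste}
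Let $(a_s)_{s\in[0,1]}$ be a smooth family of microhyperbolic symbols. Then there are solvable symbols $b_0$ and $b_1$ such that $a_0\oplus b_0$ and $a_1\oplus b_1$ are congruent.
\end{proposition}

\begin{proof}
Congruence after adding solvable symbols is an equivalence relation. It therefore suffices to relate $a:=a_{s_0}$ to $a_{s_0+\tau}$ for each $s_0$ and all small $\tau$. We do so in three steps.

\emph{(a) Each point has a neighbourhood $O$ on which $a$ equals a symbol $c$ congruent to a solvable symbol.}
After a constant congruence, $a=0\oplus I$ at the point, with $I$ diagonal with entries $\pm1$. Nearby, $a$ is congruent to $f\oplus a_{22}$, where $f:=a_{11}-a_{12}a_{22}^{-1}a_{21}$, and $a_{22}$ is congruent to $I$ by Lemma \ref{lem:sqrt}. Either block may be absent.

The admissible directions form an open cone, so we can take $e$ to be a primitive integer vector. Choose $e'$ and $\varphi$ as in Definition \ref{def:solvable}, with $\varphi=0$ at the point. The map $\xi\mapsto(\varphi,\xi\bmod\R e)$ identifies $\T^n$ with $\T\times\T^{n-1}$. Use the variables $t:=\tan(\varphi/2)\in\R\cup\{\infty\}$ and $\eta:=(\theta,\xi\bmod\R e)$, in which the point is $(\eta_0,0)$. There $f=0$ and $\partial_tf>0$, and by a constant congruence we may assume $\partial_tf=1$. Taylor's formula gives
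$$\delta^{-1}f(\eta_0+\delta^2\eta,\delta t)=t+\delta v(\delta,\eta,t)$$
with $v$ smooth. Cut $v$ off outside $|t|\leq1$, apply Lemma \ref{lem:prep} on $|\eta|\leq1$ for one small $\delta>0$, and undo the scaling. This shows that near the point $f$ is congruent to $t+\kappa(\eta)$, hence to an elementary symbol $b$, where we extend $\kappa$ by a cutoff in $\eta$. So $a=g^*(b\oplus I)g$ near the point. On a small neighbourhood $g$ is close to a constant, so it extends from there to an invertible symbol. Put $c:=g^*(b\oplus I)g$, and choose $O$ so small that $t$ is bounded on it.

\emph{(b) If $v$ is a hermitian symbol depending smoothly on $\tau$ and supported in a fixed compact subset of $O$, then $c+\tau v$ is congruent to a solvable symbol for small $\tau$.}
Remove $g$ and take the Schur complement again. Then $c+\tau v$ is congruent to $(b+\tau v_1)\oplus(I+\tau v_2)$, with $v_1$ and $v_2$ smooth in $\tau$ and supported in the same set. The second block is congruent to $I$ by Lemma \ref{lem:sqrt}. The first equals $|1+\mathrm{e}^{i\varphi}|^2(t+\kappa+\tau v_3)$, where $v_3$ vanishes for large $|t|$. It is congruent to an elementary symbol by Lemma \ref{lem:prep}.

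\emph{(c) Pasting.}
Cover $\Theta\times\T^n$ by sets $O_1,\dots,O_l$ as in (a), with symbols $c_j$. Take a subordinate partition of unity $(\phi_j)$ and put
$$a^{(j)}:=a+(\phi_1+\dots+\phi_j)(a_{s_0+\tau}-a),\qquad0\leq j\leq l.$$
Fix $j\geq1$. Choose real $\chi,\psi\in\mathrm{C}^\infty_{\rm c}(O_j)$ with $\chi=1$ on $\spt\phi_j$ and $\psi=1$ on $\spt\chi$. By (b), the symbols
$$c^-:=c_j+\psi(a^{(j-1)}-a),\qquad c^+:=c_j+\psi(a^{(j)}-a)$$
are congruent to solvable symbols for small $\tau$. Let $R$ be the $2\times2$ block rotation through the angle $\pi\chi/2$. Then
$$R^*(a^{(j-1)}\oplus c^+)R=a^{(j)}\oplus c^-.$$
Indeed, on $\spt\chi$ we have $c^-=a^{(j-1)}$ and $c^+=a^{(j)}$. On $\spt\phi_j$ the rotation exchanges the blocks, and on the rest of $\spt\chi$ all four blocks coincide. Off $\spt\chi$ we have $R=1$, $a^{(j-1)}=a^{(j)}$ and $c^-=c^+$. So $a^{(j-1)}$ is related to $a^{(j)}$ for every $j$.
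\end{proof}

\subsection{The comparison theorem}

Quantising the congruence just found produces an error $O(W)$, and we have no a priori control of the effect of such an error on $n_-$. We deal with this by building a larger, slowly varying weight into the symbol.

\begin{theorem}
\label{thm:lattice}
Let $(a_s)_{s\in[0,1]}$ be a smooth family of microhyperbolic symbols. If $A_0=\Op(a_0)+O(W)$ and $A_1=\Op(a_1)+O(W)$ are hermitian, then
$$n_-(A_1)-n_-(A_0)=\nu(a_1)-\nu(a_0)+O(\norm{W}_1).$$
\end{theorem}

\begin{proof}
For small $\epsilon>0$, the symbols $a_s-(1-s)\delta$ are microhyperbolic over the enlarged parameter set of pairs $(\theta,\delta)\in\Theta\times[0,\epsilon]$. Proposition \ref{prop:paste} gives, over that set,
\begin{equation}
\label{eq:congruence}
g^*(a_1\oplus b_1)g=(a_0-\delta)\oplus b_0
\end{equation}
with $g$ invertible and $b_0,b_1$ solvable. For $\ell\geq1$ define
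$$W_\ell(x):=\max_yW(y)(1+|x-y|/\ell)^{-q},\qquad w:=\min(\epsilon,\ell W_\ell).$$
Then $W\leq W_\ell\leq\ell^qW$ and $W_\ell(x)\leq(1+|x-y|/\ell)^qW_\ell(y)$. Consequently $|w(x)-w(y)|\leq2^qW_\ell(x)$ for $|x-y|=1$. So the map $(\theta,w)$ and the weight $W_\ell$ form a configuration whose constant in \eqref{eq:var} is independent of $\ell$. In this configuration put $G:=\Op(g)$ and $B_j:=\re\Op(b_j)$. By Lemma \ref{lem:calculus},
$$G^*(A_1\oplus B_1)G\leq\big((A_0-w)\oplus B_0\big)+C_0W_\ell,$$
with $C_0\geq1$ independent of $\ell$. We now fix $\ell:=C_0$. On sequences vanishing at the $O(\norm{W}_1)$ points where $\ell W_\ell>\epsilon$, the right side agrees as a form with $A_0\oplus(B_0+C_0W_\ell)$. Proposition \ref{prop:solvable} therefore yields
$$n_-(A_1)+\nu(b_1)\geq n_-(A_0)+\nu(b_0)-C\norm{W}_1.$$
By \eqref{eq:congruence}, $\nu(b_0)-\nu(b_1)=\nu(a_1)-\nu(a_0-\delta)$. Moreover, \eqref{eq:congruence} and \eqref{eq:volume} show that $\int n_-(a_0-\delta)\,\mathrm{d}\xi$ is Lipschitz in $\delta$, uniformly in $\theta$, because $a_1$ does not depend on $\delta$. Hence $|\nu(a_0-\delta)-\nu(a_0)|\lesssim\sum_xw(x)\lesssim\norm{W}_1$. This proves the lower bound for $n_-(A_1)-n_-(A_0)$. Reversing the family gives the upper bound.
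\end{proof}

\section{The Weyl law with sharp remainder}
\label{sec:weyl}

In this section $D_e$ is as in Theorem \ref{main:weyl} and $\Rem(\lambda):=N(\lambda)-c^+\lambda^{n/m}$. Both spectral theorems follow from the next result.

\begin{proposition}
\label{prop:window}
There are $C$ and $\lambda_0\geq2$ such that
$$|\Rem(\lambda')-\Rem(\lambda)|\leq C\lambda^{n/m}v(\lambda^{-1/m})\qquad\text{for }\lambda_0\leq\lambda\leq\lambda'\leq2\lambda.$$
For $\Omega$ inside a fixed compact set near which $D$ is defined, these constants depend on $\Omega$ and $D_e$ only through the exponent and the norm of the inclusion in {\rm(R1)} or {\rm(R2)}.
\end{proposition}

\subsection{Setup}

Cover the compact set by coordinate balls $O_1,\dots,O_l$ whose closed doubles lie in trivialising charts. Scale the coordinates so that Euclidean distance dominates Riemannian distance on the doubles. The open sets $\Omega_j:=(\Omega\cap O_j)\setminus\bigcup_{i<j}\overline{O_i}$ partition $\Omega$ up to a null set, and $\partial\Omega_j\subseteq\partial\Omega\cup\bigcup_i\partial O_i$.

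On the doubles, the eigenvalues of $\sigma_D(x,\xi)$ have moduli between $c_0|\xi|^m$ and $c_1|\xi|^m$ for some $c_1\geq c_0>0$. Fix $0<\beta<\min(1,c_0/2)$ and $0<\alpha<\beta c_0/c_1$. Choose a smooth family of real functions $(f_s)_{s\in[0,1]}$, supported in a fixed compact subset of $(0,c_0)$, such that $f_s>1$ on $(\alpha,(1+s)\beta)$, $f_s<1$ off the closure of this interval, and $f_s'\neq0$ at its endpoints. Put
$$h:=(\beta/\lambda)^{1/m},\qquad r:=h^{-n}v(h),\qquad\tau:=\lambda'/\lambda-1.$$
Then $h^{1-n}\leq r\lesssim\lambda^{n/m}v(\lambda^{-1/m})$, and
\begin{equation}
\label{eq:windowcount}
N(\lambda')-N(\lambda)=n_+(f_\tau(h^mD_e)-1)-n_+(f_0(h^mD_e)-1).
\end{equation}
From now on $h$ is small, and $f$ is any one of the $f_s$. All estimates are uniform in $s$.

Place each dilate $h^{-1}\Omega_j$ in its own copy of $\R^n$, and let $U$ be their union. Dilation and multiplication by $\rho_E^{1/2}$ identify $\Lp{2}(\Omega;E)$ unitarily with the flat space $\Lp{2}(U;\C^{\mathrm{rk}E})$. Let $\mathcal{F}$ be the operator corresponding to $f(h^mD_e)$, extended by zero to all of the copies of $\R^n$. It may couple different copies. The objects defined next are formed in each copy separately.

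Let $d(x):=\dist(x,\partial U)$. Put $\Gamma:=\{d<1\}$ in case (R1) and $\Gamma:=U\cap\{d<1\}$ in case (R2), so that $|\Gamma|\lesssim r$. Define
$$\Lambda:=\{z\in\Z^n\cap U:d(z)\geq1\},\qquad W(x):=h+\int_\Gamma(1+|x-y|)^{-q}\,\mathrm{d}y,\qquad V:=W+1_\Gamma.$$
The function $W$ is bounded and satisfies \eqref{eq:temp}. Since $\int(V-h)\lesssim r$,
\begin{equation}
\label{eq:level}
|\{V>\epsilon\}|\lesssim r/\epsilon\qquad\text{if }\epsilon\geq2h.
\end{equation}
Any point of $U$ with $d=\frac12$ is the centre of an open ball of radius $\frac12$ inside $\Gamma$. Any segment from $U\cap\{d\geq1\}$ to the complement of $U$ contains such a point. Therefore
\begin{equation}
\label{eq:lower}
W\gtrsim(1+d)^{-q}\ \text{ on }U\cap\{d\geq1\},\qquad W\gtrsim(1+\dist(\cdot,\Lambda))^{-q}\ \text{ off }U.
\end{equation}

For a lattice point $z$ near $U$, put $\sigma_z(\xi):=\sigma_D(hz,\xi)$. Let $\tilde\sigma_z:=\rho_E(hz)^{1/2}\sigma_z\rho_E(hz)^{-1/2}$, which is hermitian. The function $f(\tilde\sigma_z)$ is smooth and supported in $|\xi|<1$. Let $k_z$ be its inverse Fourier transform, and let $T$ be the hermitian matrix
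$$T(x,y):=\tfrac12(k_x+k_y)(x-y),\qquad x,y\in\Lambda.$$
To pass between $\Lambda$ and the continuum we use a Meyer scaling function \cite{meyer}, that is, a function $\phi$ with $\hat\phi\in\mathrm{C}^\infty_{\rm c}(\R^n)$, $\hat\phi=1$ on $|\xi|\leq1$ and $\sum_{z\in\Z^n}|\hat\phi(\xi+2\pi z)|^2=1$. Its integer translates are orthonormal, so $Jc:=\sum_{z\in\Lambda}c_z\phi(\cdot-z)$ is an isometry from $\ell^2(\Lambda)$ into $\Lp{2}$. Since $\hat\phi(\xi+2\pi z)=0$ for $|\xi|\leq1$ and $z\neq0$, Poisson summation gives
\begin{equation}
\label{eq:sampling}
k_z(x'-y')=\sum_{x,y\in\Z^n}\phi(x'-x)\,k_z(x-y)\,\overline{\phi(y'-y)},\qquad x',y'\in\R^n.
\end{equation}
We shall estimate the self-adjoint operator $\Err:=\mathcal{F}-JTJ^*$.

\subsection{Reduction to the lattice}

The first lemma holds for every self-adjoint realisation.

\begin{lemma}
\label{lem:interior}
We have $\norm{\Err u}\lesssim\norm{Vu}$ for all $u$.
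\end{lemma}

\begin{proof}
For $u$ supported in $\Gamma$, use $\norm{\Err}\lesssim1$. For $u$ vanishing on $U$, we have $\mathcal{F}u=0$, and $\norm{J^*u}\lesssim\norm{Wu}$ by \eqref{eq:lower} and the rapid decay of $\phi$. For the remaining region we show that
\begin{equation}
\label{eq:deep}
\norm{\Err u}\lesssim(h+R^{-q-1})\norm{u}\qquad\text{if }\spt u\subseteq U\cap\{d\geq R\},\quad R\geq1.
\end{equation}
This suffices. Indeed, split $u$ into pieces on the shells $2^i\leq d<2^{i+1}$ with $2^{iq}\leq1/h$, and one remaining piece. By \eqref{eq:lower} and $W\geq h$, we get $\norm{\Err u}\lesssim\big(1+\sum_i(h2^{iq}+2^{-i})\big)\norm{Wu}\lesssim\norm{Wu}$.

To prove \eqref{eq:deep} we may assume that $u$ lives in one copy. We first work in the dilated chart, before multiplying by $\rho_E^{1/2}$. Let $1_z$ be the indicator of the unit cube centred at $z\in\Z^n$. For non-real $\zeta$ in a bounded set, put
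$$Q_\zeta u:=\sum_z(\sigma_z(-i\nabla)-\zeta)^{-1}1_zu.$$
For multi-indices $|\mu|\leq m$, the multiplier $\xi^\mu(\sigma_z(\xi)-\zeta)^{-1}$ is a symbol of order $0$, and each of its seminorms is bounded by a power of $|\im\zeta|^{-1}$. Its kernel thus decays rapidly away from the origin, and for each $M$ there is an $M'$ with
$$\norm{1_x\partial^\mu(\sigma_z(-i\nabla)-\zeta)^{-1}1_z}\lesssim|\im\zeta|^{-M'}(1+|x-z|)^{-M}.$$
Take $\chi\in\mathrm{C}^\infty_{\rm c}(U)$, with uniformly bounded derivatives, equal to $1$ on $U\cap\{d\geq1\}$. Then $\chi Q_\zeta u$ lies in the minimal domain, and
$$(h^mD_e-\zeta)\chi Q_\zeta u-u=\sum_z\chi\big(h^mD-\sigma_z(-i\nabla)\big)(\sigma_z(-i\nabla)-\zeta)^{-1}1_zu+[h^mD,\chi]Q_\zeta u.$$
On the cube at $x$, the coefficients of $h^mD-\sigma_z(-i\nabla)$ are $O(h(1+|x-z|))$. The commutator and $1-\chi$ are supported at distance at least $R-1$ from $\spt u$. Schur's test and the self-adjointness of $D_e$ therefore give, for some $M''$,
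$$\norm{(h^mD_e-\zeta)^{-1}u-Q_\zeta u}\lesssim|\im\zeta|^{-M''}(h+R^{-q-1})\norm{u}.$$
Now use the Helffer-Sj\"ostrand formula $f(A)=\pi^{-1}\int\bar\partial\tilde f(\zeta)(A-\zeta)^{-1}\,\mathrm{d}^2\zeta$, where $\tilde f\in\mathrm{C}^\infty_{\rm c}(\C)$ extends $f$ and $\bar\partial\tilde f$ vanishes to infinite order on $\R$ \cite[Chapter 8]{DS}. It shows that $f(h^mD_e)u=\sum_zf(\sigma_z)(-i\nabla)1_zu$, up to an error as in \eqref{eq:deep}. As $\rho_E$ is Lipschitz, it follows that $\mathcal{F}u=\sum_zk_z*(1_zu)$ up to such an error.

Finally, let $y'\in\spt u$ lie in the cube at $z$. The kernel of $JTJ^*$ at $(x',y')$ is obtained from \eqref{eq:sampling} by two changes. Lattice points outside $\Lambda$ are omitted, and these are at distance at least $R-1$ from $y'$. Also $k_z$ is replaced by $\frac12(k_x+k_y)$, and $k_x-k_z$ is $O(h|x-z|)$ in every Schwartz seminorm. So the two kernels differ by $O((h+R^{-q-1})(1+|x'-y'|)^{-q})$, which proves \eqref{eq:deep}.
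\end{proof}

The boundary condition enters only through the next lemma.

\begin{lemma}
\label{lem:layer}
We have $n_+(\Err-\frac12)\lesssim r$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:interior}, we can fix $\epsilon>0$ so that $\norm{(1-1_Y)\Err}\leq\frac18$ for $Y:=\{V>\epsilon\}$. By \eqref{eq:level}, $|Y|\lesssim r$. If $A$ has norm $\lesssim1$ from $\Lp{2}$ to $\Lp{\infty}$, then the squared Hilbert-Schmidt norm of $1_YA$ is $\lesssim r$. So $1_YA$ is within $\frac18$ in norm of an operator of rank $O(r)$. This applies to $A=JTJ^*$. It remains to show that $1_Y\mathcal{F}$ is within $\frac14$ of an operator of rank $O(r)$.

Put $s:=m$ in case (R1). In both cases $f(h^mD_e)u$ has an extension to $X$, linear in $u$, with $\Sob^{s,2}$-norm $\lesssim h^{-s}\norm{u}$. Cutting it off to each chart and dilating, we obtain $\tilde u$ with
$$\mathcal{F}u=1_U\rho_E^{1/2}\tilde u,\qquad\norm{\,|\nabla|^s\tilde u}\lesssim\norm{u}.$$
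In case (R2), split $\tilde u$ at a large fixed frequency $R$. The high frequency part has norm $\lesssim R^{-s}\norm{u}$. The low frequency part is bounded pointwise by $CR^{n/2-s}\norm{u}$, as $s<n/2$, so the first paragraph applies to it.

In case (R1), $W\gtrsim1$ on $\Gamma$, and hence on every unit cube meeting $Y$. By \eqref{eq:level} there are $O(r)$ such lattice cubes. Subdivide them into cubes of a small fixed side $\delta$, and on each of these project $\tilde u$ onto the polynomials of degree less than $m$. This map has rank $O(r)$, and by Poincar\'e's inequality the error is $\lesssim\delta^m\norm{u}$.
\end{proof}

\begin{lemma}
\label{lem:bracket}
For a suitable $C$, with $W$ restricted to $\Lambda$,
$$n_-(1-T+CW)\leq n_+(\mathcal{F}-1)\leq n_-(1-T-CW)+Cr.$$
\end{lemma}

\begin{proof}
Lemma \ref{lem:interior} says that $\Err^2\lesssim V^2$. Hence $\Err^2\lesssim V$, and $|\Err|\lesssim V$ by operator monotonicity of the square root. Also $J^*VJ\lesssim W$, because $|Jc(x)|^2\lesssim\sum_z|c_z|^2|\phi(x-z)|$ and $\int V(x)|\phi(x-z)|\,\mathrm{d}x\lesssim W(z)$. So $J^*(\mathcal{F}-1)J\geq T-CW-1$, which gives the first inequality.

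For the second, write $u=Jc+u'$ with $J^*u'=0$. By Lemma \ref{lem:layer}, imposing $O(r)$ linear conditions on $u'$ ensures that $\ip{\Err u',u'}\leq\frac12\norm{u'}^2$. Then
\begin{align*}
\ip{(\mathcal{F}-1)u,u}&\leq\ip{(T-1)c,c}+\ip{\Err Jc,Jc}+2\norm{\Err Jc}\norm{u'}-\tfrac12\norm{u'}^2\\
&\leq\ip{(T-1)c,c}+\ip{(\Err+2\Err^2)Jc,Jc}\leq\ip{(T+CW-1)c,c}.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of the Weyl law}
\label{subsec:weylproof}

\begin{proof}[Proof of Proposition \ref{prop:window}]
The matrices in Lemma \ref{lem:bracket} are direct sums over the copies of $\R^n$, so we work in one copy. Choose an integer $L\geq1/h$, of size $O(1/h)$, larger than four times the diameter of $U\cup\Gamma$. Embed $\Lambda$ in $(\Z/L\Z)^n$ and define $W$ there by the same formula, using distance on the torus $\R^n/L\Z^n$. This leaves $W$ unchanged on $\Lambda$, and $\norm{W}_1\lesssim r$.

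Let $\Theta'$ be the compact set of hermitian matrix polynomials $\rho_E(x)^{1/2}\sigma_D(x,\cdot)\rho_E(x)^{-1/2}$, with $x$ in the closed coordinate ball. We regard it as a subset of the space of hermitian homogeneous polynomials of degree $m$. On $\Theta:=\{0,1\}\times\Theta'\times[0,1]$ define
$$a_s(\theta,\xi):=1-\theta_0f_{s\tau}(\sigma(\xi)),\qquad\theta=(\theta_0,\sigma,\tau),\quad\xi\in[-\pi,\pi]^n.$$
This is a smooth family of symbols, as $a_s=1$ for $|\xi|\geq1$. It is microhyperbolic. Indeed, $a_s$ has a kernel only if $\theta_0=1$ and one of $\alpha$ and $(1+s\tau)\beta$ is an eigenvalue of $\sigma(\xi)$. They cannot both be eigenvalues, since $\beta/\alpha>c_1/c_0$. Hence
$$\xi\cdot\nabla_\xi a_s=-m\,\sigma(\xi)f_{s\tau}'(\sigma(\xi))$$
is a non-zero scalar on the kernel.

Put $\theta(z):=(1,\tilde\sigma_z,\tau)$ for $z\in\Lambda$, and let $\theta$ take one fixed value with $\theta_0=0$ off $\Lambda$. Between neighbours in $\Lambda$, the map $\theta$ changes by $O(h)$. If $z\in\Lambda$ has a neighbour outside $\Lambda$, then $d(z)<2$, so $W\gtrsim1$ at both points by \eqref{eq:lower}. Thus we have a configuration.

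Let $T_0$ and $T_1$ be the matrices $T$ for $f_0$ and $f_\tau$. Extend $1-T_j\pm CW$ by the identity off $\Lambda$, which does not change $n_-$. The result is $\Op(a_j)+O(W)$. To see this, note that $\Op(1-a_j)$ has the entries $k_x(x-y)$, $x\in\Lambda$, periodised in $y\in\Z^n$. Replacing $k_x$ by $\frac12(k_x+k_y)$ for $y\in\Lambda$ costs $O(h)$. If $y\notin\Lambda$ then $|x-y|\geq d(x)-1$, so $|k_x(x-y)|\lesssim W(x)(1+|x-y|)^{-2q}$ by \eqref{eq:lower}.

Apply Theorem \ref{thm:lattice} with opposite signs in front of $CW$ at the two ends, in both orders. By \eqref{eq:windowcount} and Lemma \ref{lem:bracket}, $N(\lambda')-N(\lambda)$ equals, up to $O(r)$, the sum over the copies of
$$\nu(a_1)-\nu(a_0)=\big((\lambda')^{n/m}-\lambda^{n/m}\big)\,h^n\sum_{z\in\Lambda}c(hz),\qquad c(x):=\int_{\R^n}\Tr1_{(0,1)}(\sigma_D(x,\xi))\frac{\mathrm{d}\xi}{(2\pi)^n}.$$
The function $c$ is Lipschitz: in polar coordinates it is a multiple of the integral over $|\xi|=1$ of $\Tr\psi(\sigma_D)$, where $\psi(t)=1_{(0,\infty)}(t)|t|^{-n/m}$ is smooth away from $0$. By \eqref{eq:lower}, $V\gtrsim1$ on the symmetric difference of $U$ and the union of the unit cubes centred in $\Lambda$. So this set has measure $O(r)$, and $\sum_{z\in\Lambda}c(hz)=h^{-n}\int_{\Omega_j}c\,\mathrm{d}x+O(r)$. Summing over $j$ gives $\Rem(\lambda')-\Rem(\lambda)=O(r)$.
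\end{proof}

\begin{proof}[Proof of Theorem \ref{main:weyl}]
Put $t_i:=(2^{-i}\lambda)^{-1/m}$, and sum Proposition \ref{prop:window} over the intervals $[2^{-i}\lambda,2^{1-i}\lambda]$ with $i\geq1$ and $2^{-i}\lambda\geq\lambda_0$. This gives $|\Rem(\lambda)|\lesssim1+\sum_it_i^{-n}v(t_i)$. As $v$ is increasing, $t_i^{-n}v(t_i)\lesssim\int_{t_i}^{t_{i+1}}v(t)t^{-n-1}\,\mathrm{d}t$, and the theorem follows.
\end{proof}

\subsection{The Dirichlet Laplacian}
\label{subsec:dirichlet}

\begin{proof}[Proof of Theorem \ref{main:dirichlet}]
All constants in this proof depend only on $n$. Put $d(x):=\dist(x,\partial\Omega)$, $v_0(t):=|\Omega\cap\{d<t\}|$ and $r(\lambda):=\lambda^{n/2}v_0(\lambda^{-1/2})$. By translation and scaling we may assume $\Omega\subseteq(0,1)^n$.

We first remove the term $t$ from $v(t)$. Extension by zero and interpolation give (R2) with $s=\frac12$ and a universal norm. So Proposition \ref{prop:window} holds uniformly over open subsets of $(0,1)^n$. Apply it at $l^2\lambda$ and $l^2\lambda'$ to the union of the $l^n$ disjoint sets $l^{-1}(\Omega+z)$, $z\in\{0,\dots,l-1\}^n$. For large $l$ we get
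$$l^n|\Rem(\lambda')-\Rem(\lambda)|\lesssim l^n\lambda^{n/2}\big(v_0(\lambda^{-1/2})+l^{-1}\lambda^{-1/2}\big).$$
Letting $l\to\infty$ shows that $|\Rem(\lambda')-\Rem(\lambda)|\lesssim r(\lambda)$ whenever $0<\lambda\leq\lambda'\leq2\lambda$.

Next, we have
\begin{equation}
\label{eq:doubling}
v_0(at)\lesssim a^nv_0(t)\qquad\text{for }a\geq1.
\end{equation}
Indeed, take a maximal $t$-separated subset of $\Omega\cap\{d=t/2\}$. The open balls of radius $t/2$ about its points are disjoint and lie in $\Omega\cap\{d<t\}$, while the balls of radius $(a+1)t$ cover $\Omega\cap\{t\leq d<at\}$. By \eqref{eq:doubling} and monotonicity of $v_0$, we have $r(s\lambda)\lesssim(1+s^{n/2})r(\lambda)$ for all $s>0$. Dyadic summation gives
$$|\Rem(s\lambda)-\Rem(\lambda)|\lesssim(1+s^{n/2}+|\log s|)\,r(\lambda).$$
Integrating against $\mathrm{e}^{-s}\,\mathrm{d}s$, and writing $k_t^\Omega$ for the Dirichlet heat kernel, we obtain
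$$\Rem(\lambda)=\int_\Omega\Big(k^\Omega_{1/\lambda}(x,x)-\Big(\frac{\lambda}{4\pi}\Big)^{n/2}\Big)\mathrm{d}x+O(r(\lambda)).$$
By domain monotonicity and the maximum principle on the ball of radius $d(x)$ about $x$, the integrand is $O(\lambda^{n/2}\mathrm{e}^{-\lambda d(x)^2/4})$. Its integral is $O(r(\lambda))$ by \eqref{eq:doubling}.
\end{proof}

\appendix

\section{Lemmas on hermitian matrix functions}
\label{app:prep}

\begin{lemma}
\label{lem:sqrt}
If $A$ and $cA$ are hermitian matrices and $\norm{c-1}<1$, then $cA=c^{1/2}A(c^{1/2})^*$, where $c^{1/2}$ is given by the binomial series.
\end{lemma}

\begin{proof}
We have $cA=Ac^*$. The series has real coefficients, so $c^{1/2}A=A(c^{1/2})^*$.
\end{proof}

A local preparation theorem for hermitian matrix functions is due to Dencker \cite{dencker}. We need a perturbative variant that is global in $t$ and smooth at $t=\infty$. We derive it from the scalar Malgrange-Mather division theorem (see \cite{mather} and \cite[Section 7.5]{horI}), in the following form. Let $P$ be a real monic polynomial in $t$ whose coefficients depend smoothly on parameters. Then any smooth function of $t\in\R$ and the parameters, vanishing for large $|t|$, equals a smooth multiple of $P$ plus a polynomial in $t$ of lower degree with smooth coefficients.

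\begin{lemma}
\label{lem:prep}
Let $\eta$ range over a neighbourhood of a compact subset $Y$ of a manifold. Let $\kappa(\eta)$ and $v(\tau,\eta,t)$ be smooth hermitian $k\times k$ matrix functions, with $v=0$ for $|t|\geq t_0$. For every sufficiently small real $\tau$,
$$t+\kappa(\eta)+\tau v(\tau,\eta,t)=g(\eta,t)^*(t+\tilde\kappa(\eta))g(\eta,t),$$
where $\tilde\kappa$ is smooth and hermitian near $Y$, and $g$ is smooth and invertible near $Y\times(\R\cup\{\infty\})$.
\end{lemma}

\begin{proof}
Let $z$ range over a bounded open set of complex $k\times k$ matrices. Any smooth matrix function of $t\in\R$ and parameters can be written as
\begin{equation}
\label{eq:division}
Q\,(t+z)+R,
\end{equation}
where $Q$ and $R$ are smooth in all variables, including $z$, and $R$ is independent of $t$. Indeed, $t+z$ is invertible for large $|t|$, so we may assume that the function vanishes there. Divide its entries by $|\det(t+z)|^2$, which is a left multiple of $t+z$ by Cramer's rule. Then divide the polynomial remainder algebraically by $t+z$ on the right.

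Write $v$ in the form \eqref{eq:division}. For small $\tau$, the implicit function theorem gives a smooth solution $z=z(\tau,\eta)$ of $z=\kappa+\tau R(\tau,\eta,z)$ near $Y$. Then
$$f:=t+\kappa+\tau v=c\,(t+z),\qquad c:=1+\tau Q.$$
For large $|t|$ we have $Q=-R(t+z)^{-1}$. So $c$ is smooth at $t=\infty$, and $c=1+O(\tau)$ uniformly. Dividing again, write $Q^*=Q_1(t+z)+R_1$. Then $c^*=\tau Q_1(t+z)+M$, where $M:=1+\tau R_1$ is independent of $t$.

For small $\tau$ we have $\partial_tf>0$, so each ordered eigenvalue of $f$ increases strictly from $-\infty$ to $\infty$. The dimensions of the spaces $\ker f(t)=\ker(t+z)$, $t\in\R$, therefore add up to $k$, and these eigenspaces of $z$ span $\C^k$. For $u\in\ker(t+z)$,
$$0=f(t)^*u=(t+z^*)c(t)^*u=(t+z^*)Mu=(z^*M-Mz)u.$$
Hence $z^*M=Mz$, and also $z^*M^*=M^*z$. With $H:=\re M=1+O(\tau)$, the matrix $H(t+z)$ is thus hermitian. Lemma \ref{lem:sqrt} applies to $f=(cH^{-1})H(t+z)$ and gives the claim, with
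$$g:=H^{1/2}\big((cH^{-1})^{1/2}\big)^*,\qquad\tilde\kappa:=H^{1/2}zH^{-1/2}.$$
\end{proof}

\setlength{\parskip}{0pt}
\end{document}
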